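\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,textwidth=6.25in,textheight=9.25in,centering]{geometry}
\usepackage{amsmath,amssymb,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\dd}{\,d}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}
\allowdisplaybreaks[1]
\title[Cubic moments beyond the local bound]{Cubic moments of eigenfunctions beyond the local bound}
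\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35P20, 58J50; Secondary 42B20, 11F67}
\keywords{Laplace eigenfunctions, cubic moments, negative curvature, quasimodes, Hecke--Maass forms, oscillatory integrals}

\begin{document}
\begin{abstract}
We prove that the cubic moments of $L^2$-normalized eigenfunctions of frequency $\lambda$ on a closed negatively curved surface are $O(\lambda^{-1/6}(\log\lambda)^{-3/2})$. This improves the bound $O(\lambda^{-1/6})$ of Wang and Zhang. The estimate extends to spectral windows of logarithmic width, and for these it is attained on every such surface. On nonpositively curved surfaces with Anosov geodesic flow, each of the local estimates of Wang and Zhang gains the same logarithmic factor, so that cubic moments decay even over flat regions. The proof relates the determinant of a long-time phase to the index form. We also bound the cubic moment locally by $\lambda^{-1/4}$ times the $L^4$ norm. For Hecke--Maass forms on the modular surface and on compact quaternionic surfaces we obtain the rate $\lambda^{-1/4+\varepsilon}$. This yields a subconvex bound for triple product $L$-functions in which all three forms vary.
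\end{abstract}
\maketitle

\section{Introduction}

According to the random-wave model of Berry \cite{Berry}, high-frequency eigenfunctions of a chaotic system should have Gaussian value distribution. Let $(M,g)$ be a closed negatively curved surface, and let $e_\lambda$ be real with $-\Delta_ge_\lambda=\lambda^2e_\lambda$ and $\|e_\lambda\|_2=1$. The Gaussian moment conjecture asserts that
\begin{equation}\label{eq:conjecture}
\lim_{\lambda\to\infty}\int_Mwe_\lambda^q\dd V_g=\frac{\mathbb E[Z^q]}{\Vol_g(M)^{q/2}}\int_Mw\dd V_g
\end{equation}
for all $w\in C^\infty(M)$ and integers $q\ge0$, where $Z$ is a standard Gaussian.

The case $q=2$ is open in general. The case $q=3$, in which the limit is zero, was recently settled by Wang and Zhang \cite{WZ}. On an arbitrary surface with Gaussian curvature $K_g$, they showed that
\begin{equation}\label{eq:WZ}
\int we_\lambda^3\dd V_g=
\begin{cases}
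O(1)&\text{always},\\
o(1)&\text{if $K_g\ne0$ almost everywhere on $\{w\ne0\}$},\\
O(\lambda^{-\frac1{6+2m}})&\text{if $\sum_{j=0}^m|\nabla^jK_g|>0$ on $\supp w$}.
\end{cases}
\end{equation}
These bounds hold for local solutions of the eigenvalue equation and are optimal in that class. They give the same rate $\lambda^{-1/6}$ on a hyperbolic surface as on the round sphere, where it is attained. This leaves open how much further cancellation comes from global geometry or from arithmetic.

We show that negative curvature contributes the factor $(\log\lambda)^{-3/2}$, which is optimal for spectral windows of logarithmic width. For Hecke eigenfunctions we raise the exponent from $1/6$ to $1/4$.

\subsection{Logarithmic cubic decay and sharpness}
Let $(M,g)$ be a closed connected surface and $w\in C^\infty(M)$. Put $P=\sqrt{-\Delta_g}$, and let $V(\mu,\delta)$ be the span of the eigenfunctions of $P$ with eigenvalue in $[\mu-\delta,\mu+\delta]$. Our geometric hypothesis is
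\begin{equation}\label{eq:G}
K_g\le0\text{ on }M,\quad\text{and every geodesic ray starting in $\supp w$ meets }\{K_g<0\}.
\end{equation}
If $K_g\le0$, this holds whenever $K_g<0$ on $\supp w$. It also holds for every $w$ when $K_g\le0$ and the geodesic flow is Anosov \cite{Eberlein}.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:G}. Let $\lambda\ge3$, and let $u_1,u_2,u_3\in V(\lambda,1/\log\lambda)$ be $L^2$-normalized; for example, $u_1=u_2=u_3=e_\lambda$. The following estimates are uniform in $u_1,u_2,u_3$.

\textup{(i)} With no further assumption,
\[
\left|\int_Mwu_1u_2u_3\dd V_g\right|\le C(\log\lambda)^{-3/2}.
\]

\textup{(ii)} If $K_g\ne0$ almost everywhere on $\{w\ne0\}$, the integral is $o((\log\lambda)^{-3/2})$.

\textup{(iii)} If $\sum_{j=0}^m|\nabla^jK_g|>0$ on $\supp w$ for an integer $m\ge0$, then
\[
\left|\int_Mwu_1u_2u_3\dd V_g\right|\le C\lambda^{-\frac1{6+2m}}(\log\lambda)^{-3/2}.
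\]
\end{theorem}

Part (i) gives the cubic case of \eqref{eq:conjecture} on all nonpositively curved Anosov surfaces. This includes weights supported in a flat region, where local solutions need not decay at all. The condition on rays cannot simply be omitted, since decay fails on a flat torus \cite[Proposition~5.1]{WZ}.

\begin{corollary}\label{cor:negative}
On a closed surface of negative curvature, every $L^2$-normalized eigenfunction with $\lambda\ge3$ satisfies
\[
\left|\int_Mwe_\lambda^3\dd V_g\right|\le C_{g,w}\,\lambda^{-1/6}(\log\lambda)^{-3/2}.
\]
\end{corollary}

When the curvature is negative on $\supp w$, we determine the exact order of magnitude, and the frequencies need not be equal. Fix $0<\kappa\le1$. We call $(\lambda_1,\lambda_2,\lambda_3)$ \emph{admissible} if
\[
\lambda_i\le\lambda/\kappa,\qquad \lambda_i+\lambda_j-\lambda_k\ge\kappa\lambda\qquad\text{whenever }\{i,j,k\}=\{1,2,3\}.
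\]
Thus the $\lambda_j$ are the sides of a nondegenerate triangle of size $\lambda$. Set
\[
\cN(\delta_1,\delta_2,\delta_3)=\sup\left\{\left|\int_Mwu_1u_2u_3\dd V_g\right|:u_j\in V(\lambda_j,\delta_j),\ \|u_j\|_2\le1\right\}.
\]

\begin{theorem}\label{thm:sharp}
Suppose that $K_g\le0$ on $M$, $w\not\equiv0$, and $K_g<0$ on $\supp w$. There is $C_0\ge1$ such that, for all large $\lambda$ and all admissible triples,
\begin{equation}\label{eq:sharp}
\cN(\delta_1,\delta_2,\delta_3)\approx\lambda^{-1/6}(\delta_1\delta_2\delta_3)^{1/2},\qquad C_0/\log\lambda\le\delta_j\le1.
\end{equation}
The upper bound holds for $1/\log\lambda\le\delta_j\le1$. For every large $\lambda$, some real normalized $u\in V(\lambda,C_0/\log\lambda)$ satisfies $|\int_Mwu^3\dd V_g|\ge c\lambda^{-1/6}(\log\lambda)^{-3/2}$.
\end{theorem}

\subsection{Power decay on arithmetic surfaces}
Our second improvement is local. It shows that the rate $\lambda^{-1/6}$ can be approached only by solutions whose mass concentrates. For an open set $U$, let
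\[
\cE_U(u)=\iint_{U\times U}\frac{|u(x)|^2|u(y)|^2}{d_g(x,y)^{3/2}}\dd V_g(x)\dd V_g(y).
\]

\begin{theorem}\label{thm:local}
Let $U$ be a relatively compact open subset of a connected surface, let $w\in C_c^\infty(U)$, and assume $K_g\ne0$ on $\supp w$. Let $(\lambda_1,\lambda_2,\lambda_3)$ be admissible, $\lambda\ge1$, and let $u_j\in L^2(U)$ solve $-\Delta_gu_j=\lambda_j^2u_j$ on $U$. Then
\begin{equation}\label{eq:local}
\left|\int_Uwu_1u_2u_3\dd V_g\right|\le C\|u_3\|_2\cdot\min
\begin{cases}
\lambda^{-1/6}\|u_1\|_2\|u_2\|_2,\\
\lambda^{-1/4}\cE_U(u_1)^{1/4}\cE_U(u_2)^{1/4},\\
\lambda^{-1/4}\|u_1\|_{8/3}\|u_2\|_{8/3},
\end{cases}
\end{equation}
with all norms taken on $U$. The constant depends on $w$ only through its support and finitely many derivatives. In particular, if $\|e_\lambda\|_{L^2(U)}=1$, then
\[
\left|\int_Uwe_\lambda^3\dd V_g\right|\le C\lambda^{-1/4}\|e_\lambda\|_{L^4(U)}.
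\]
\end{theorem}

For Hecke eigenfunctions the required nonconcentration is available.

\begin{theorem}\label{thm:arithmetic}
Let $X=\Gamma\backslash\HH$, where $\Gamma$ is $\mathrm{SL}_2(\mathbb Z)$ or the norm-one group of a maximal order in an indefinite quaternion division algebra over $\mathbb Q$. Let $w$ be a smooth function on $X$ whose covariant derivatives of each order are bounded. If $\varphi_1,\varphi_2,\varphi_3$ are $L^2$-normalized Hecke--Maass cusp forms with admissible frequencies, then for every $\varepsilon>0$,
\[
\left|\int_Xw\varphi_1\varphi_2\varphi_3\dd V_g\right|\le C_\varepsilon\lambda^{-1/4+\varepsilon}.
\]
\end{theorem}

\begin{corollary}\label{cor:L}
Even Hecke--Maass cusp forms for $\mathrm{SL}_2(\mathbb Z)$ with admissible frequencies satisfy
\[
|L(\tfrac12,\varphi_1\times\varphi_2\times\varphi_3)|\le C_\varepsilon\lambda^{3/2+\varepsilon}.
\]
\end{corollary}

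The analytic conductor here has size $\lambda^8$, so the convexity bound is $\lambda^{2+\varepsilon}$.

\begin{remark}
We do not obtain a power saving over $\lambda^{-1/6}$ on a general negatively curved surface. By Theorem~\ref{thm:sharp}, any improvement of Corollary~\ref{cor:negative} must use a property of eigenfunctions that fails in windows of logarithmic width. Theorem~\ref{thm:arithmetic} is also not expected to be optimal: for $w=1$, the Lindel\"of hypothesis gives $\lambda^{-1+\varepsilon}$.
\end{remark}

\subsection{Relation to previous work}
The closest earlier work is that of Wang and Zhang \cite{WZ}. We follow their reduction to a trilinear oscillatory integral at a Fermat point, and Lemma~\ref{lem:fermat} extends their curvature identity to unequal frequencies. They estimate the integral by the fold theorem of Pan and Sogge \cite{PanSogge}. We use a dyadic argument instead, which keeps track of concentration. It is a variable-coefficient version of arguments of Li \cite{LiXiaochun}, Xiao \cite{Xiao}, and Gressman and Xiao \cite{GressmanXiao} for forms of convolution type, where the exponents $1/6$ and $1/4$ already appear. The optimality of $1/4$ for bounded inputs is open even for those forms; see Christ \cite{Christ}.

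Logarithmic improvements through the universal cover go back to B\'erard \cite{Berard}. Sharp $L^q$ bounds for logarithmic windows are due to Hassell and Tacy \cite{HassellTacy}, Huang and Sogge \cite{HuangSogge}, and Zhang \cite{Zhang}. Such bounds do not detect the cancellation in a signed moment. The nondegeneracy that we use is related to the absence of geodesic rectangles, which Sogge, Xi, and Zhang \cite{SXZ} exploited for geodesic periods; see also Blair \cite{Blair}.

On the modular surface, Watson \cite{Watson} proved the rate $\lambda^{-1/6+\varepsilon}$ for the unweighted cubic moment, and Huang \cite{Huang} proved $\lambda^{-1/12+\varepsilon}$ for compactly supported weights. Huang and S\"odergren \cite{HuangSodergren} obtained the unweighted rate $\lambda^{-1+\varepsilon}$ for almost all forms. Our arithmetic inputs are Ki's $L^4$ bound \cite{Ki} and, on compact surfaces, a standard large sieve estimate of the kind discussed by Humphries and Khan \cite{HumphriesKhan}. The triple product bounds of Bernstein and Reznikov \cite{BR} and of Blomer, Jana, and Nelson \cite{BJN} concern the different regime in which two forms are fixed.

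\subsection{Proof outline and organization}
Section~\ref{sec:local} contains the local estimates and the proof of Theorem~\ref{thm:local}. In Section~\ref{sec:long} we study the spectral measure of a product $wu_2u_3$. Its Fourier transform at large times is an oscillatory integral in four functions, whose determinant is a nonzero multiple of the determinant of the index form. These times therefore contribute only about $\lambda^{-1/2}$, well below the local term $\lambda^{-1/3}$. It follows that shrinking one window to width $\delta$ gains $\delta^{1/2}$, and the gain can be taken in all three factors. Section~\ref{sec:arithmetic} treats arithmetic surfaces. Section~\ref{sec:sharpness} uses the long-time estimate again to prove the lower bound in \eqref{eq:sharp}.

\subsection{Notation}
Constants may depend on $g$, $w$, and $\kappa$, but not on the frequencies or the windows. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. A family of functions is \emph{uniformly smooth} if it is bounded in every $C^N$. A term is \emph{negligible} if it is $O(\lambda^{-N})$ for every $N$, times the relevant $L^2$ norms. We put $\sigma_j=\lambda_j/\lambda$ and $\widehat k(t)=\int e^{-its}k(s)\dd s$. Bounded frequencies are covered by elliptic estimates, so $\lambda$ is always large.

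\section{Local integral estimates}\label{sec:local}

\subsection{A basic estimate}
We need H\"ormander's $L^2$ estimate with auxiliary integration variables and with polynomial control of the constant.

\begin{lemma}\label{lem:L2}
For $d\ge1$ and $n\ge0$ there are integers $k,C$ with the following property. Let $A\ge2$, let $a(X,Y,\theta)$ be supported in a ball of radius $A$ in $\R^d\times\R^d\times\R^n$, and let $\psi$ be real. Suppose that $a$ and $\nabla\psi$ have $C^k$ norm at most $A$ on the $A^{-1}$-neighborhood of $\supp a$, and that
\[
|\nabla_\theta\psi|+|\det\cM|\ge A^{-1}\quad\text{on }\supp a,\qquad
\cM=\begin{pmatrix}\psi_{XY}&\psi_{X\theta}\\ \psi_{\theta Y}&\psi_{\theta\theta}\end{pmatrix}.
\]
Then, for $\mu\ge1$,
\[
\left|\int e^{i\mu\psi}a\,F(X)G(Y)\dd X\dd Y\dd\theta\right|\le A^C\mu^{-(d+n)/2}\|F\|_2\|G\|_2.
\]
\end{lemma}
\begin{proof}
Split $a$ into $A^{O(1)}$ pieces supported in cubes of side $\rho=A^{-C_1}$. If $C_1$ is large, then on a fixed dilate of each cube either $|\nabla_\theta\psi|\ge(4A)^{-1}$ or $|\det\cM|\ge(4A)^{-1}$. In the first case, integrate by parts in $\theta$.

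In the second case, write $\theta=\theta_1+\theta_2$ and average over $\theta_1$ against a bump function of integral one supported in $|\theta_1|\le\rho$. The integral becomes a bilinear form in $Z=(X,\theta_1)$ and $W=(Y,\theta_2)$, applied to $F$ and $G$ multiplied by cutoffs in $\theta_1$ and $\theta_2$. Its phase $\widetilde\psi(Z,W)=\psi(X,Y,\theta_1+\theta_2)$ has mixed Hessian $\cM$. For large $C_1$,
\[
|\nabla_W(\widetilde\psi(Z,W)-\widetilde\psi(Z',W))|\ge A^{-O(1)}|Z-Z'|,
\]
and the higher $W$-derivatives of this difference are at most $A^{O(1)}|Z-Z'|$. Integration by parts bounds the $TT^*$ kernel by $A^{O(1)}(1+\mu|Z-Z'|)^{-d-n-1}$. Schur's test completes the proof.
\end{proof}

\subsection{Reduction to distance operators}\label{sec:reduction}
Let $M$ be closed and fix a small $\tau_0>0$. Choose $\varrho\in\mathcal S(\R)$ with $\widehat\varrho\ge0$, $\supp\widehat\varrho\subset(\tau_0,2\tau_0)$, and $\varrho(0)=1$. Then $|\varrho|\ge1/2$ on $[-1,1]$. Define
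\[
S_\mu=\varrho(\mu-P),\qquad
\Lambda(f_1,f_2,f_3)=\int_Mw\prod_{j=1}^3S_{\lambda_j}f_j\dd V_g,
\]
and let $\|\Lambda\|$ be the norm of this form on $L^2(M)^3$. Note that
\begin{equation}\label{eq:invert}
u\in V(\mu,\delta),\ \delta\le1\quad\Longrightarrow\quad u=S_\mu f,\quad f\in V(\mu,\delta),\quad\|f\|_2\le2\|u\|_2.
\end{equation}

By \cite[Lemma~5.1.3]{Sogge}, the kernel of $S_\mu$ is $\mu^{1/2}e^{i\mu d_g(x,y)}A_\mu(x,y)+O(\mu^{-N})$, where $A_\mu$ is uniformly smooth and supported where $d_g(x,y)\approx\tau_0$. The remainder is negligible in $\Lambda$. By a fixed partition of unity, we may restrict $x$ and $y$ to small coordinate balls. In the second ball write $y=Y_t(s)=se+te^\perp$, where $e$ is a Euclidean unit vector. There is an arc $\Theta$ of fixed length such that, for $e\in\Theta$, these lines are uniformly transverse to the geodesics coming from the first ball.

The corresponding piece of $S_{\lambda_j}f$ is an integral, over a bounded range of $t$, of terms $E_jf_t$. Here $f_t(s)=f(Y_t(s))$ is cut off to the ball, and
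\begin{equation}\label{eq:E}
E_jf(x)=\lambda^{1/2}\int e^{i\lambda\phi_j(x,s)}a_j(x,s)f(s)\dd s,\qquad\phi_j(x,s)=\sigma_jd_g(x,Y(s)),
\end{equation}
with $Y=Y_t$ and $a_j$ uniformly smooth. We have $\int\|f_t\|_2\dd t\lesssim\|f\|_2$. Let $\bv_j=\nabla_xd_g(x,Y(s))$, and let $\bn_j$ be its rotation by $\pi/2$. The eikonal equation, the smallness of $\tau_0$, and transversality give
\begin{equation}\label{eq:alpha}
\nabla_x^2\phi_j=\sigma_j\alpha_j\bn_j\otimes\bn_j,\qquad
\nabla_x\partial_s\phi_j=\sigma_j\beta_j\bn_j,\qquad\alpha_j\approx|\beta_j|\approx1.
\end{equation}
Freezing one coordinate of $x$ and using Lemma~\ref{lem:L2} with $d=1$, $n=0$, we get
\begin{equation}\label{eq:EL2}
\|E_jf\|_2\lesssim\|f\|_2.
\end{equation}

\subsection{A trilinear estimate}
For $\Phi(s_1,s_2,s_3)$, subscripts denote derivatives. Put
\[
q_\Phi=\Phi_{33}-\frac{\Phi_{13}\Phi_{23}}{\Phi_{12}},\qquad D=\Phi_{23}\partial_1-\Phi_{13}\partial_2,\qquad
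\cE_1(f)=\iint\frac{|f(s)|^2|f(s')|^2}{|s-s'|^{1/2}}\dd s\dd s'.
\]

\begin{lemma}\label{lem:trilinear}
Let $\Phi$ be real and uniformly smooth on a fixed cube, with $\Phi_{12}$, $\Phi_{13}$, $\Phi_{23}$, and $Dq_\Phi$ bounded away from zero. Let $b$ be uniformly smooth and supported in a sufficiently small fixed concentric cube. Then $I=\lambda^{1/2}\int e^{i\lambda\Phi}b\prod_jf_j(s_j)\dd s$ satisfies
\[
|I|\lesssim\|f_3\|_2\min\left\{\lambda^{-1/6}\|f_1\|_2\|f_2\|_2,\ \lambda^{-1/4}\cE_1(f_1)^{1/4}\cE_1(f_2)^{1/4}\right\}.
\]
\end{lemma}
\begin{proof}
We may assume that the $f_j$ are supported in the sides of the cube. Write $s=(x,y,z)$. By Cauchy--Schwarz in $z$, we have $|I|^2\le\lambda\|f_3\|_2^2J$, where
\[
J=\int e^{i\lambda[\Phi(x,y,z)-\Phi(x',y',z)]}b(x,y,z)\overline{b(x',y',z)}\,f_1(x)\overline{f_1(x')}f_2(y)\overline{f_2(y')}
\]
is an integral in all five variables. Given $r_0\ge\lambda^{-1/2}$, a smooth dyadic partition in $y-y'$ gives $J=J_0+\sum_rJ_r$. Here $|y-y'|\le2r_0$ in $J_0$, and $r/2\le|y-y'|\le2r$ in $J_r$, for $r=2r_0,4r_0,\dots$. Only small $r$ occur.

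In $J_0$, fix $y,y'$ and apply Lemma~\ref{lem:L2} with $X=x$, $Y=x'$, and $\theta=z$. The determinant is $\Phi_{13}(x,y,z)\Phi_{13}(x',y',z)$. Integrating in $y,y'$ gives
\[
|J_0|\lesssim\lambda^{-1}r_0\|f_1\|_2^2\|f_2\|_2^2.
\]

In $J_r$, consider first the region $|x-x'|\ge C_1r$, with $C_1\geq 2$ large. There the first $z$-derivative of the phase has size $|x-x'|$, and the higher ones are $O(|x-x'|)$. Since $\lambda r\ge\lambda^{1/2}$, this region is negligible. In the remaining region substitute $x'=x-ru$ and $y'=y-rv$, so that $|u|\le2C_1$ and $1/2\le|v|\le2$. The oscillatory factor is $e^{i\lambda r\psi_r}$, where
\[
\psi_r=\frac{\Phi(x,y,z)-\Phi(x-ru,y-rv,z)}r=\psi_0+O_{C^N}(r),\qquad\psi_0=u\Phi_1+v\Phi_2.
\]
Take $X=(x,u)$, $Y=(y,v)$, and $\theta=z$. With $\partial=u\partial_1+v\partial_2$, the phase $\psi_0$ has
\[
\partial_z\psi_0=u\Phi_{13}+v\Phi_{23},\qquad
\det\cM=\det\begin{pmatrix}\partial\Phi_{12}&\Phi_{12}&\partial\Phi_{13}\\ \Phi_{12}&0&\Phi_{13}\\ \partial\Phi_{23}&\Phi_{23}&\partial\Phi_{33}\end{pmatrix}=-\Phi_{12}^2\,\partial q_\Phi.
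\]
The two linear forms $u\Phi_{13}+v\Phi_{23}$ and $\partial q_\Phi$ in $(u,v)$ have determinant $-Dq_\Phi$. Hence $|\partial_z\psi_0|+|\det\cM|\ge c$, and the same holds for $\psi_r$ when $r$ is small. Let
\[
N_r(f)^2=\iint_{|s-s'|\le2C_1r}|f(s)|^2|f(s')|^2\dd s\dd s'.
\]
The function $f_1(x)\overline{f_1(x-ru)}$ on $|u|\le2C_1$ has $L^2$ norm $r^{-1/2}N_r(f_1)$, and likewise for $f_2$. The Jacobian of the substitution is $r^2$. Up to a negligible term, Lemma~\ref{lem:L2} therefore gives $|J_r|\lesssim r(\lambda r)^{-3/2}N_r(f_1)N_r(f_2)$. Altogether,
\[
|I|^2\lesssim\|f_3\|_2^2\left(r_0\|f_1\|_2^2\|f_2\|_2^2+\lambda^{-1/2}\sum_rr^{-1/2}N_r(f_1)N_r(f_2)\right).
\]
For the first estimate, take $r_0=\lambda^{-1/3}$ and use $N_r(f)\le\|f\|_2^2$. For the second, take $r_0=\lambda^{-1/2}$ and use Cauchy--Schwarz in $r$, together with
\[
\|f\|_2^4+\sum_rr^{-1/2}N_r(f)^2\lesssim\cE_1(f).\qedhere
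\]
\end{proof}

\subsection{Weighted Fermat points}
Let $\phi_1,\phi_2,\phi_3$ be as in \eqref{eq:E}. If $\sum_j\sigma_j\bv_j$ is small, the vectors $\sigma_j\bv_j$ nearly form a triangle with sides $\sigma_j$. By admissibility, they are then uniformly pairwise independent, and
\[
\mathcal H=\sum_j\nabla_x^2\phi_j=\sum_j\sigma_j\alpha_j\bn_j\otimes\bn_j
\]
is uniformly positive. Near such a point, $\sum_j\phi_j(x,s_j)$ has a unique critical point $x_c(s)$. Let $\Phi(s)$ be the critical value. For equal frequencies the next lemma is contained in \cite[Lemma~3.3]{WZ}.

\begin{lemma}\label{lem:fermat}
There are smooth functions $q_j$ and $\omega_j$, with $|\omega_j|\approx1$, such that
\begin{equation}\label{eq:rankone}
\Phi_{ij}=\delta_{ij}q_j+\omega_i\omega_j.
\end{equation}
Moreover, $|Dq_\Phi|\approx|K_g(x_c)|$.
\end{lemma}
\begin{proof}
Differentiating the critical point equation gives $\partial_jx_c=-\sigma_j\beta_j\mathcal H^{-1}\bn_j$, and so
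\[
\Phi_{ij}=\delta_{ij}\partial_s^2\phi_j-\sigma_i\sigma_j\beta_i\beta_j\langle\mathcal H^{-1}\bn_i,\bn_j\rangle.
\]
Let $B$ be the $2\times3$ matrix with columns $(\sigma_j\alpha_j)^{1/2}\bn_j$. Then $\mathcal H=BB^T$, and $B^T\mathcal H^{-1}B$ is the orthogonal projection onto $(\ker B)^\perp$. Since $\sum_j\sigma_j\bn_j=0$, the kernel is spanned by the vector with entries $(\sigma_j/\alpha_j)^{1/2}$. Consequently
\[
\langle\mathcal H^{-1}\bn_i,\bn_j\rangle=\frac{\delta_{ij}}{\sigma_j\alpha_j}-\frac1{Z\alpha_i\alpha_j},\qquad Z=\sum_j\frac{\sigma_j}{\alpha_j}.
\]
This proves \eqref{eq:rankone} with
\[
q_j=\partial_s^2\phi_j-\frac{\sigma_j\beta_j^2}{\alpha_j},\qquad\omega_j=\frac{\sigma_j\beta_j}{\alpha_jZ^{1/2}},
\]
evaluated at $(x_c,s_j)$. In particular, $q_\Phi=q_3(x_c,s_3)$.

Regard $q_3$ as a function of $(x,s_3)$. The Riccati equation, and the first two $s$-derivatives of $|\nabla_x\phi_3|^2=\sigma_3^2$, give
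\[
\bv_3(\alpha_3)=-\alpha_3^2-K_g,\qquad\bv_3(\beta_3)=-\alpha_3\beta_3,\qquad\bv_3(\partial_s^2\phi_3)=-\sigma_3\beta_3^2.
\]
Hence $\bv_3(q_3)=-\sigma_3\beta_3^2\alpha_3^{-2}K_g$. Now $Ds_3=0$ and $D\Phi_3=0$, while $\Phi_3=\partial_s\phi_3(x_c,s_3)$. By \eqref{eq:alpha}, the vector $Dx_c$ is therefore parallel to $\bv_3$. The formula for $\partial_jx_c$ and the independence of $\bn_1,\bn_2$ show that $|Dx_c|\approx1$. The chain rule finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
\begin{proposition}\label{prop:local}
Let $M$ be closed and $K_g\ne0$ on $\supp w$. For admissible triples, $|\Lambda(f_1,f_2,f_3)|$ is bounded by the right side of \eqref{eq:local}, with $U=M$ and $u_j=f_j$. In particular, $\|\Lambda\|\lesssim\lambda^{-1/6}$.
\end{proposition}
\begin{proof}
Consider $\int w\prod_jE_jf_{j,t_j}\dd V_g$ for fixed $t_1,t_2,t_3$. Split the support in $(x,s_1,s_2,s_3)$ into a bounded number of small pieces. A piece on which $|\sum_j\nabla_x\phi_j|\ge c$ is negligible. On any other piece, stationary phase in $x$ \cite[Corollary~1.1.8]{Sogge} gives
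\begin{equation}\label{eq:reduced}
\lambda^{1/2}\int e^{i\lambda\Phi(s)}b(s)\prod_{j=1}^3f_{j,t_j}(s_j)\dd s,
\end{equation}
where $b$ is uniformly smooth and has small support. By Lemma~\ref{lem:fermat}, we may apply Lemma~\ref{lem:trilinear}.

Integration in the $t_j$ proves the first bound. The third follows in the same way from the Hardy--Littlewood--Sobolev inequality $\cE_1(f)\lesssim\|f\|_{8/3}^4$. For the second bound we use the freedom in the direction $e\in\Theta$. In polar coordinates,
\[
\int_\Theta\int\cE_1(f_t)\dd t\dd e\lesssim\iint\frac{|f(y)|^2|f(y')|^2}{|y-y'|^{3/2}}\dd y\dd y'\lesssim\cE_M(f),
\]
where $y,y'$ range over the coordinate ball. Thus some $e\in\Theta$ satisfies $\int\cE_1(f_t)^{1/4}\dd t\lesssim\cE_M(f)^{1/4}$. All constants are uniform in $e$, so we may make this choice for $f_1$ and for $f_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
After a partition of unity, $w$ is supported in a small ball. Embed a larger ball of $U$ isometrically in a closed surface. Let $\chi_0$ be supported in the larger ball and equal to one within distance $3\tau_0$ of $\supp w$. By finite propagation speed,
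\[
[\varrho(\lambda_j-P)+\varrho(\lambda_j+P)](\chi_0u_j)=(1+\varrho(2\lambda_j))u_j\quad\text{on }\supp w.
\]
The operator $\varrho(\lambda_j+P)$ is negligible from $L^2$ to $L^\infty$. Proposition~\ref{prop:local} with $f_j=\chi_0u_j$ now gives \eqref{eq:local}. The last assertion follows from $\|u\|_{8/3}^2\le\|u\|_2\|u\|_4$.
\end{proof}

Where the curvature may vanish, we quote the local estimates of Wang and Zhang. They prove \eqref{eq:WZ} by bounding $\int w\prod_jE_jf_j\dd V_g$ for arbitrary $f_j\in L^2(\R)$; see \cite[proof of Lemma~2.1, Lemma~3.5, and Section~3.4]{WZ}. After integration in the $t_j$, their result reads as follows.

\begin{proposition}[Wang--Zhang]\label{prop:WZ}
If $\lambda_1=\lambda_2=\lambda_3=\lambda$, then $\|\Lambda\|$ satisfies each of the three bounds in \eqref{eq:WZ} under the corresponding hypothesis.
\end{proposition}

This proposition is needed only for Theorem~\ref{thm:main}, and not for its case (iii) with $m=0$.

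\section{Long-time estimates and the upper bounds}\label{sec:long}

In this section $M$ is closed and \eqref{eq:G} holds. Let $\widetilde M$ be the universal cover, with distance $\widetilde d$ and deck group $\Gamma$. By compactness, there is $L>0$ such that
\begin{equation}\label{eq:L}
\int_0^L|K_g(\ell(t))|\dd t\ge c>0
\end{equation}
for every unit-speed geodesic $\ell$ starting in $\supp w$. If $K_g<0$ on $\supp w$, every $L>0$ has this property. Constants in this section may depend on $L$.

\subsection{The wave kernel}
We consider multipliers $\Psi$ such that, for some $T\ge1$,
\begin{equation}\label{eq:Psi}
\supp\widehat\Psi\subset\{2L\le|t|\le T\},\qquad\widehat\Psi\text{ is uniformly smooth}.
\end{equation}

\begin{lemma}\label{lem:kernel}
For $\mu\ge1$, the kernel of $\Psi(P-\mu)$ equals
\[
\mu^{1/2}\sum_{\gamma\in\Gamma}\sum_\pm e^{\pm i\mu\widetilde d(x,\gamma x')}a_\pm(x,\gamma x')+O(e^{CT}\mu^{-1}).
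\]
The amplitudes are supported where $L\le\widetilde d\le T$, and only $O(e^{CT})$ terms occur. For $L/2\le\widetilde d\le T+1$, the derivatives of $a_\pm$ and $\widetilde d$ of order $N$ are $O(e^{C_NT})$.
\end{lemma}
\begin{proof}
We have
\[
\Psi(P-\mu)+\Psi(-P-\mu)=\frac1\pi\int\widehat\Psi(t)e^{-it\mu}\cos(tP)\dd t,
\]
and the second operator on the left has kernel $O(T\mu^{-N})$. The kernel of $\cos(tP)$ is the sum over $\Gamma$ of the corresponding kernel on $\widetilde M$. Finite propagation speed and volume growth leave $O(e^{CT})$ terms.

Put $r=\widetilde d(x,x')$. For $t>0$ and a sufficiently large fixed $n$, the Hadamard parametrix on $\widetilde M$ is
\[
\frac{\sin(t\widetilde P)}{\widetilde P}(x,x')=\sum_{j=0}^nw_j(x,x')(t^2-r^2)_+^{j-1/2}+R(t,x,x').
\]
Here $|\partial_t^kR|\le Ce^{Ct}$ for $k\le2$, and the derivatives of $w_j$ and $r^2$ of each fixed order are $O(e^{Cr})$. See \cite{Berard}, \cite[Section~3.6]{Hangzhou}, and \cite{Blair}. The cosine kernel is the $t$-derivative of this expression. One integration by parts shows that $R$ contributes $O(e^{CT}\mu^{-1})$. The $j$th term contributes $\pi^{-1}w_j$ times
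\[
e^{-i\mu r}\int_0^\infty e^{-i\mu\rho}\rho^{j-1/2}(2r+\rho)^{j-1/2}(i\mu\widehat\Psi-\widehat\Psi')(r+\rho)\dd\rho.
\]
For $r\le3L/2$ the integrand is smooth and compactly supported in $\rho>0$, so the integral is $O(e^{CT}\mu^{-N})$. For $r\ge L$, the integral and each of its $r$-derivatives are $O(e^{CT}\mu^{1/2})$. Insert a cutoff in $r$ between $L$ and $3L/2$. Negative $t$ gives the other sign.
\end{proof}

\subsection{The index form and a quadrilinear estimate}
Consider a geodesic in $\widetilde M$ of length $r$, with endpoints $x,x'$ and unit normals $\bn,\bn'$ at these points. For a solution of $J''+K_gJ=0$ along it, let
\[
\cI=\int_0^r\bigl((J')^2-K_gJ^2\bigr)\dd t.
\]
We regard $\cI$ as a quadratic form in $(J(0),J(r))\in\R^2$. By the second variation formula, the covariant Hessian of $\widetilde d$ on $\widetilde M\times\widetilde M$ is
\begin{equation}\label{eq:second}
\nabla^2\widetilde d\,\bigl((W,W'),(W,W')\bigr)=\cI\bigl(\langle W,\bn\rangle,\langle W',\bn'\rangle\bigr).
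\end{equation}

\begin{lemma}\label{lem:index}
If $x$ and $x'$ lie over $\supp w$ and $r\ge L$, then $\det\cI\ge c>0$.
\end{lemma}
\begin{proof}
For $0\le t\le L$ we have $J(0)^2\le2J(t)^2+2L\int_0^L(J')^2$. Multiply by $|K_g|$ and integrate over $[0,L]$. Since $K_g\le0$, \eqref{eq:L} gives $J(0)^2\lesssim\cI$. The same argument at the other endpoint gives $J(r)^2\lesssim\cI$.
\end{proof}

\begin{proposition}\label{prop:long}
Let $(\lambda_1,\lambda_2,\lambda_3)$ be admissible and let $\Psi$ satisfy \eqref{eq:Psi}. If $H=w\,S_{\lambda_2}f_2\,S_{\lambda_3}f_3$, then
\[
|\langle\Psi(P-\lambda_1)H,H\rangle|\le Ce^{CT}\lambda^{-1/2}\|f_2\|_2^2\|f_3\|_2^2.
\]
\end{proposition}
\begin{proof}
Since $\|H\|_1\lesssim\|f_2\|_2\|f_3\|_2$, the remainder in Lemma~\ref{lem:kernel} is acceptable. Apply the reduction of Section~\ref{sec:reduction} to both copies of $H$, using primes for the second. Fix the four slicing parameters, the deck transformation, and the sign. It remains to bound
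\begin{equation}\label{eq:quadrilinear}
\lambda^{5/2}\int e^{i\lambda\psi}a\,F(s_2,s_2')G(s_3,s_3')\dd x\dd x'\dd s_2\dd s_2'\dd s_3\dd s_3'.
\end{equation}
Here $F$ and $G$ are tensor products of slices of $f_2,\overline{f_2}$ and of $f_3,\overline{f_3}$, and
\[
\psi=\pm\sigma_1\widetilde d(x,\gamma x')+\phi_2(x,s_2)+\phi_3(x,s_3)-\phi_2'(x',s_2')-\phi_3'(x',s_3').
\]
We identify a neighborhood of $x'$ with its image under $\gamma$. On $\supp a$, both points lie over $\supp w$ and are at distance at least $L$.

We apply Lemma~\ref{lem:L2} with $X=(s_2,s_2')$, $Y=(s_3,s_3')$, and $\theta=(x,x')$. Suppose that $|\nabla_\theta\psi|$ is less than a small constant. At each endpoint, three vectors of lengths $\sigma_1,\sigma_2,\sigma_3$ then nearly sum to zero. Admissibility gives
\begin{equation}\label{eq:angles}
|\langle\bv_j,\bn\rangle|\ge c,\qquad|\langle\bv_j',\bn'\rangle|\ge c,\qquad j=2,3.
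\end{equation}

Let $\cM_0$ be obtained from $\cM$ by replacing $\psi_{\theta\theta}$ with the covariant Hessian. For the $\theta$-columns use the orthonormal basis $\bn_2,\bn_2',\bv_2,\bv_2'$, and for the $\theta$-rows use $\bn_3,\bn_3',\bv_3,\bv_3'$. These changes of basis have determinant of size one. We have $\psi_{XY}=0$. By \eqref{eq:alpha}, each $X$-row has exactly one nonzero entry, in the column $\bn_2$ or $\bn_2'$. Likewise, each $Y$-column has exactly one nonzero entry, in the row $\bn_3$ or $\bn_3'$. These four entries have size one.

Expanding along these rows and columns leaves the $2\times2$ block of $\nabla^2_\theta\psi$ with rows $\bv_3,\bv_3'$ and columns $\bv_2,\bv_2'$. The four local phases do not contribute to this block, because $\nabla_x^2\phi_j$ annihilates $\bv_j$. By \eqref{eq:second},
\begin{equation}\label{eq:determinant}
|\det\cM_0|\approx\bigl|\langle\bv_2,\bn\rangle\langle\bv_3,\bn\rangle\langle\bv_2',\bn'\rangle\langle\bv_3',\bn'\rangle\bigr|\det\cI.
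\end{equation}
This is bounded below by \eqref{eq:angles} and Lemma~\ref{lem:index}.

The coordinate and covariant Hessians differ by $O(|\nabla_\theta\psi|)$, and all entries of $\cM$ are $O(e^{CT})$. Hence $|\nabla_\theta\psi|+|\det\cM|\ge ce^{-CT}$ throughout $\supp a$. Lemma~\ref{lem:L2} with $d=2$, $n=4$, and $A=Ce^{CT}$ bounds \eqref{eq:quadrilinear} by $Ce^{CT}\lambda^{5/2-3}\|F\|_2\|G\|_2$. Now integrate in the slicing parameters and sum over the $O(e^{CT})$ deck transformations.
\end{proof}

\subsection{Proof of the upper bounds}
Let $\{e_k\}$ be a real orthonormal basis with $Pe_k=\mu_ke_k$. The spectral measure of $H\in L^2(M)$ is
\[
\nu_H=\sum_k|\langle H,e_k\rangle|^2\delta_{\mu_k}.
\]
For the rest of the paper, fix an even real $\chi\in C_c^\infty((-3,3))$ equal to one on $[-2,2]$. Also fix a Schwartz function $k_+\ge\mathbf1_{[-1,1]}$ with $\supp\widehat k_+\subset[-1,1]$.

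\begin{proposition}\label{prop:transfer}
Assume \eqref{eq:G}. For admissible triples and $1/\log\lambda\le\delta_j\le1$,
\[
\cN(\delta_1,\delta_2,\delta_3)\lesssim(\delta_1\delta_2\delta_3)^{1/2}\|\Lambda\|+\lambda^{-1/5}.
\]
\end{proposition}
\begin{proof}
Fix $f_2,f_3$ in the unit ball of $L^2(M)$, and let $H$ be as in Proposition~\ref{prop:long}. Put $T=\min\{\delta_1^{-1},c_0\log\lambda\}$, with $c_0>0$ small and fixed. Then $T\approx\delta_1^{-1}$. With suprema taken over unit vectors,
\begin{align*}
\sup_{f_1\in L^2}|\Lambda(f_1,f_2,f_3)|^2&=\int|\varrho(\lambda_1-s)|^2\dd\nu_H(s),\\
\sup_{f_1\in V(\lambda_1,\delta_1)}|\Lambda(f_1,f_2,f_3)|^2&\le\int k_+(T(s-\lambda_1))|\varrho(\lambda_1-s)|^2\dd\nu_H(s).
\end{align*}
Write $k_+(Ts)=k_0(s)+k_1(s)$, where $\widehat k_0(t)=T^{-1}\widehat k_+(t/T)\chi(t/(L+1))$. Then $\|k_0\|_\infty\lesssim T^{-1}$. The Fourier transform of $|\varrho|^2$ is supported in $[-\tau_0,\tau_0]$, so $\Psi(s)=k_1(s)|\varrho(-s)|^2$ satisfies \eqref{eq:Psi} with $T+1$ in place of $T$. For small $c_0$, Proposition~\ref{prop:long} bounds its contribution by $C\lambda^{-2/5}$. Thus
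\[
\sup_{f_1\in V(\lambda_1,\delta_1)}|\Lambda(f_1,f_2,f_3)|\lesssim\delta_1^{1/2}\sup_{f_1\in L^2}|\Lambda(f_1,f_2,f_3)|+\lambda^{-1/5}.
\]
This holds for arbitrary $f_2,f_3$ in the unit ball, and the indices can be permuted. Apply it to each of the three factors in turn, and use \eqref{eq:invert}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and of the upper bound in Theorem~\ref{thm:sharp}]
We have
\[
\lambda^{-1/5}=o\bigl(\lambda^{-1/6}(\log\lambda)^{-3/2}\bigr).
\]
The upper bound in \eqref{eq:sharp}, and with it Corollary~\ref{cor:negative}, follows from Propositions~\ref{prop:local} and~\ref{prop:transfer}. Theorem~\ref{thm:main} follows from Propositions~\ref{prop:WZ} and~\ref{prop:transfer}.
\end{proof}

\section{Global estimates on arithmetic surfaces}\label{sec:arithmetic}

Let $X$ be as in Theorem~\ref{thm:arithmetic}. We identify functions on $X$ with $\Gamma$-invariant functions on $\HH$, and put
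\[
\cE^*(u)=\int_X\int_{\{z'\in\HH:\,d_g(z,z')<2\}}\frac{|u(z)|^2|u(z')|^2}{d_g(z,z')^{3/2}}\dd V_g(z')\dd V_g(z).
\]

\subsection{The energy of a Hecke--Maass form}
\begin{lemma}\label{lem:energy}
A normalized Hecke--Maass cusp form $\varphi$ of frequency $\lambda$ satisfies $\cE^*(\varphi)\lesssim_\varepsilon\lambda^\varepsilon$.
\end{lemma}
\begin{proof}
The kernel is integrable, so $\cE^*(\varphi)\lesssim\|\varphi\|_4^4$. On the modular surface, Ki's theorem \cite[Theorem~1]{Ki} states that $\|\varphi\|_{L^4(X)}^4\lesssim_\varepsilon\lambda^\varepsilon$, which proves the lemma.

Now let $X$ be compact, and let $q$ be the discriminant of the algebra. We may take $\varphi$ real. Let $f$ run over an orthonormal Hecke basis, with frequencies $\mu_f$. The heat kernel $p_s$ of $\HH$ satisfies $\int_0^1s^{-3/4}p_s(r)\dd s\gtrsim r^{-3/2}$ for $r<2$. Therefore
\begin{equation}\label{eq:spectral-energy}
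\cE^*(\varphi)\lesssim\int_0^1s^{-3/4}\langle e^{s\Delta_g}\varphi^2,\varphi^2\rangle\dd s\lesssim\sum_f(1+\mu_f)^{-1/2}|\langle\varphi^2,f\rangle|^2.
\end{equation}
The terms with $\mu_f\le2$ contribute $O(1)$. Those with $\mu_f\ge\lambda/2$ contribute $O(\lambda^{-1/2}\|\varphi\|_4^4)$, which is $O(1)$ by Sogge's bound $\|\varphi\|_4\lesssim\lambda^{1/8}$ \cite{Sogge1988}. It suffices to show that
\begin{equation}\label{eq:dyadic}
\sum_{R\le\mu_f\le2R}|\langle\varphi^2,f\rangle|^2\lesssim\lambda^\varepsilon R^{1/2},\qquad2\le R\le\lambda/2.
\end{equation}

By the Jacquet--Langlands correspondence, the nonconstant $f$ correspond to distinct newforms of level $q$. Watson's formula \cite[Theorem~3]{Watson} states that $|\langle\varphi^2,f\rangle|^2$ is either zero or a bounded multiple of the completed version of
\[
\frac{L(\frac12,f)L(\frac12,\ad\varphi\times f)}{L(1,\ad\varphi)^2L(1,\ad f)}.
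\]
By Stirling's formula, the gamma factors have size $(\lambda R)^{-1}$. The denominator is $\gtrsim\lambda^{-\varepsilon}$ by \cite{HL}. Thus \eqref{eq:dyadic} follows from Cauchy--Schwarz and the two bounds
\begin{equation}\label{eq:moments}
\sum_{R\le\mu_f\le2R}|L(\tfrac12,f)|^2\lesssim R^{2+\varepsilon},\qquad
\sum_{R\le\mu_f\le2R}|L(\tfrac12,\ad\varphi\times f)|^2\lesssim\lambda^{2+\varepsilon}R.
\end{equation}

We recall the standard proof of \eqref{eq:moments}. The spectral large sieve \cite[Theorem~2]{DI}, with the harmonic weights removed, gives for the Hecke eigenvalues $\tau_f(n)$
\[
\sum_{\mu_f\le2R}\Bigl|\sum_{n\le N}a_n\tau_f(n)\Bigr|^2\lesssim(RN)^\varepsilon(R^2+N)\sum_{n\le N}|a_n|^2.
\]
The analytic conductors in \eqref{eq:moments} are $O(R^2)$ and $O(\lambda^4R^2)$. The approximate functional equation \cite[Theorem~5.3]{IK} and Mellin inversion reduce the central values to Dirichlet polynomials of lengths $R^{1+\varepsilon}$ and $N=\lambda^{2+\varepsilon}R$, with cutoffs independent of $f$. The first bound follows at once.

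For the second, the Euler factors at primes dividing $q$ have uniformly summable coefficients at $s=1/2$. The remaining series is
\[
\sum_{(mn,q)=1}A(m,n)\tau_f(n)(m^2n)^{-s},
\]
where $A(m,n)$ are the coefficients of $\ad\varphi$. The Hecke relation
\[
A(m,n)=\sum_{d\mid(m,n)}\mu(d)A(m/d,1)A(1,n/d)
\]
and Li's bound for Rankin--Selberg $L$-functions near $s=1$ \cite{LiXiannan} give
\[
\sum_{\substack{m,n\le N\\(mn,q)=1}}\frac{|A(m,n)|^2}{mn}\lesssim\lambda^\varepsilon.
\]
Apply Cauchy--Schwarz in $m$ with weight $1/m$, and then the large sieve in $n$. The result is $O(\lambda^\varepsilon(R^2+N))$, as required.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Theorem~\ref{thm:arithmetic}]
We localize by unfolding, as in \cite[Section~4.4]{WZ}. Let $\eta$ be a smooth radial bump on $\HH$ of integral one and radius $1/2$. Let $B_p\subset\HH$ be the unit ball about a lift of $p\in X$. Cusp forms are bounded, so
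\[
\int_Xw\varphi_1\varphi_2\varphi_3\dd V_g=\int_X\int_{B_p}\eta(d_g(p,z))(w\varphi_1\varphi_2\varphi_3)(z)\dd V_g(z)\dd V_g(p).
\]
By homogeneity of $\HH$, Theorem~\ref{thm:local} applies to the inner integral with a constant independent of $p$. Unfolding also gives
\[
\int_X\cE_{B_p}(u)\dd V_g(p)\lesssim\cE^*(u),\qquad\int_X\|u\|_{L^2(B_p)}^2\dd V_g(p)\lesssim\|u\|_{L^2(X)}^2.
\]
H\"older's inequality in $p$, with exponents $4,4,2$, now yields
\[
\left|\int_Xw\varphi_1\varphi_2\varphi_3\dd V_g\right|\lesssim\lambda^{-1/4}\cE^*(\varphi_1)^{1/4}\cE^*(\varphi_2)^{1/4}.
\]
Lemma~\ref{lem:energy} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:L}]
Write $\lambda_j^2=1/4+t_j^2$. The $t_j$ satisfy the triangle inequalities, so the exponential factors from Stirling's formula cancel in Watson's formula. This leaves
\[
\left|\int_X\varphi_1\varphi_2\varphi_3\dd V_g\right|^2\approx\frac{L(\frac12,\varphi_1\times\varphi_2\times\varphi_3)}{\prod_jL(1,\ad\varphi_j)}\prod_{\pm,\pm}|t_1\pm t_2\pm t_3|^{-1/2}.
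\]
The last product has size $\lambda^{-2}$, and $L(1,\ad\varphi_j)\lesssim\lambda^\varepsilon$ by \cite{LiXiannan}. Apply Theorem~\ref{thm:arithmetic} with $w=1$.
\end{proof}

\section{Sharpness}\label{sec:sharpness}

We prove the lower bound in Theorem~\ref{thm:sharp}, under the hypotheses of that theorem. Moving each $\lambda_j$ by $O(\lambda^{1/2})$ preserves admissibility with $\kappa/2$ in place of $\kappa$. The upper bound already proved is therefore uniform under such shifts.

\subsection{Windows of unit width}
\begin{lemma}\label{lem:unit}
There are constants $A\ge1$ and $c>0$ with the following property. For large $\lambda$, there are $\mu_j$ with $|\mu_j-\lambda_j|\le A-1$ and unit vectors $u_j\in V(\mu_j,1)$ such that
\[
\left|\int_Mwu_1u_2u_3\dd V_g\right|\ge c\lambda^{-1/6}.
\]
\end{lemma}
\begin{proof}
Choose $p$ with $w(p)\ne0$, and unit vectors $\bv_j\in T_pM$ with $\sum_j\sigma_j\bv_j=0$. Let $Y_j$ be the geodesic with $Y_j(0)=\exp_p(-\tau_0\bv_j)$ that is perpendicular to the geodesic from $p$. Define $E_j$ by \eqref{eq:E}, with a fixed amplitude of small support equal to one near $(p,0)$. Then $x_c(0)=p$, and the amplitude in \eqref{eq:reduced} satisfies $|b(0)|\ge c$.

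Let $\rho=\epsilon\lambda^{-1/3}$, with $\epsilon>0$ small and fixed. Take $0\le\zeta\in C_c^\infty(\R)$ with $\zeta(0)>0$. With $q_j$ and $\omega=(\omega_1,\omega_2,\omega_3)$ from \eqref{eq:rankone} evaluated at $s=0$, put
\[
f_j(s)=\rho^{-1/2}\zeta(s/\rho)e^{-i\lambda(\Phi_j(0)s+q_js^2/2)},\qquad h_j=E_jf_j.
\]
Taylor's formula and the substitution $s=\rho\xi$ give
\[
\left|\int_Mwh_1h_2h_3\dd V_g\right|=\lambda^{1/2}\rho^{3/2}\left|\int e^{i\lambda\rho^2(\omega\cdot\xi)^2/2}e^{i\epsilon^3R(\xi)}b(\rho\xi)\prod_j\zeta(\xi_j)\dd\xi\right|,
\]
where $R$ is uniformly smooth. Since $\lambda\rho^2\to\infty$, stationary phase in the direction $\omega$ shows that the right side equals
\[
\sqrt{2\pi}\,|\omega|^{-1}\rho^{1/2}\left|b(0)\int_{\omega^\perp}\prod_j\zeta(\xi_j)+O(\epsilon^3)+o(1)\right|.
\]
For small $\epsilon$, this is at least $c\lambda^{-1/6}$.

Because $\lambda|\nabla_x\phi_j|=\lambda_j$, the operator $\lambda^{-N}(\Delta_g+\lambda_j^2)^NE_j$ again has the form \eqref{eq:E}. By \eqref{eq:EL2} and the spectral theorem, $\|(P-\lambda_j)^Nh_j\|_2\le C_N$ for every $N$. Write $h_j=\sum_{k\in\mathbb Z}h_{j,k}$, where $h_{j,k}$ has spectrum in $[\lambda_j+k,\lambda_j+k+1)$. Then $\|h_{j,k}\|_2\le C_N(1+|k|)^{-N}$.

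By Sobolev embedding, the sum over $|k|>\lambda^{1/2}$ is negligible in $L^\infty$. By the upper bound in \eqref{eq:sharp}, the other triples with $\max_j|k_j|>A-1$ contribute $O(A^{-1}\lambda^{-1/6})$ in total. For a large fixed $A$, one of the remaining $O(A^3)$ triples contributes at least $c\lambda^{-1/6}$. Normalize its three factors.
\end{proof}

\subsection{Shrinking a window}
The next lemma transfers a lower bound from a window of fixed width to a narrow window with a prescribed center.

\begin{lemma}\label{lem:shrink}
Given $A\ge1$ and $c_1>0$, there are $c_2>0$ and $C_0\ge1$ such that the following holds for large $\lambda$. For $j=2,3$, let $u_j\in V(\mu_j,\epsilon_j)$ be unit vectors, where $|\mu_j-\lambda_j|\le A$ and $1/\log\lambda\le\epsilon_j\le1$. Let $\nu$ be the spectral measure of $wu_2u_3$, and put $B=\epsilon_2\epsilon_3\lambda^{-1/3}$. If $\nu([\lambda_1-A,\lambda_1+A])\ge c_1B$, then
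\[
\nu([\lambda_1-\delta,\lambda_1+\delta])\ge c_2\delta B,\qquad C_0/\log\lambda\le\delta\le1.
\]
\end{lemma}
\begin{proof}
By duality and the upper bound in \eqref{eq:sharp},
\begin{equation}\label{eq:unitmass}
\nu([s-1,s+1])\le CB\qquad(|s-\lambda_1|\le\lambda^{1/2}).
\end{equation}
Also $\nu(\R)\lesssim\|u_2\|_\infty^2\lesssim\lambda$. These constants are fixed before the parameter $L$ below is chosen.

Let $k_-(s)=(1-s^2)k_+(Rs)/\|k_+\|_\infty$. For a large fixed $R$,
\[
k_-\le\mathbf1_{[-1,1]}\le k_+,\qquad\widehat k_\pm(0)>0,\qquad\supp\widehat k_\pm\subset[-R,R].
\]
Since $K_g<0$ on $\supp w$, any $0<L<1$ is allowed in Proposition~\ref{prop:long}. Let $\chi_L$ be the real function with Fourier transform $\chi(t/L)$, and put $m_L=\int\chi_L(s-\lambda_1)\dd\nu(s)$.

For $k=k_\pm$ and $C_0/\log\lambda\le\delta\le A$, split the Fourier transform of $k(s/\delta)$ as
\[
\delta\widehat k(0)\chi(t/L)+\delta\bigl(\widehat k(\delta t)-\widehat k(0)\bigr)\chi(t/L)+\delta\widehat k(\delta t)\bigl(1-\chi(t/L)\bigr).
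\]
The second term is supported in $|t|\le3L$, and its $j$th derivative is $O(\delta L^{1-j})$. Its inverse transform is thus $O(\delta L^2(1+L|s|)^{-4})$. By \eqref{eq:unitmass}, it contributes $O(\delta LB)+O_L(\lambda^{-1})$. The third term satisfies \eqref{eq:Psi} with $T=1+R/\delta$. If $C_0$ is large in terms of $L$, then \eqref{eq:invert} and Proposition~\ref{prop:long} bound its contribution by $O_L(\lambda^{-2/5})$. Since $\delta B\ge\lambda^{-1/3}(\log\lambda)^{-3}$, we conclude that
\begin{equation}\label{eq:density}
\int k\Bigl(\frac{s-\lambda_1}\delta\Bigr)\dd\nu(s)=\delta\widehat k(0)m_L+O(\delta LB)+o(\delta B).
\end{equation}
The constant in the $O$-term is independent of $L$.

Take $k=k_+$ and $\delta=A$ in \eqref{eq:density}. For small $L$, the hypothesis gives $m_L\ge cB$, with $c$ independent of $L$. Now take $k=k_-$. After decreasing $L$ if necessary, the right side of \eqref{eq:density} is at least $c_2\delta B$.
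\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:sharp}]
Start with the functions of Lemma~\ref{lem:unit}. By Cauchy--Schwarz, the spectral measure of $wu_2u_3$ gives mass at least $c^2\lambda^{-1/3}$ to $[\lambda_1-A,\lambda_1+A]$. Apply Lemma~\ref{lem:shrink} with $\epsilon_2=\epsilon_3=1$, and replace $u_1$ by the normalized projection of $\overline{wu_2u_3}$ onto $V(\lambda_1,\delta_1)$. The new triple integral has modulus at least $c\delta_1^{1/2}\lambda^{-1/6}$.

The product $wu_1u_3$ now satisfies the hypothesis of Lemma~\ref{lem:shrink}, with the indices permuted and $B=\delta_1\lambda^{-1/3}$. Replace $u_2$ in the same way, and then $u_3$, with $B=\delta_1\delta_2\lambda^{-1/3}$. Taking the largest of the three constants $C_0$, we obtain
\[
\cN(\delta_1,\delta_2,\delta_3)\ge c\lambda^{-1/6}(\delta_1\delta_2\delta_3)^{1/2}.
\]

Finally, let $\lambda_j=\lambda$ and $\delta_j=C_0/\log\lambda$. The window is invariant under complex conjugation. At the cost of a factor $8$, we may therefore take the $u_j$ real, with norm at most one. In the identity
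\[
24u_1u_2u_3=\sum_{\substack{\iota\in\{\pm1\}^3\\\iota_1\iota_2\iota_3=1}}(\iota_1u_1+\iota_2u_2+\iota_3u_3)^3,
\]
each linear combination is real, lies in the same window, and has norm at most $3$. One of them, after normalization, is the required function $u$.
\end{proof}

\end{document}
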